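\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
\newcommand{\bk}{\mathbf k}
\newcommand{\bn}{\mathbf n}
\newcommand{\veps}{\varepsilon}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\mathrm{Tr}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title[Normal algebraic continued fractions]{On the L\'evy constants and the normality of algebraic continued fractions over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

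\begin{document}

\begin{abstract}
Real algebraic numbers of degree at least three are expected to have the continued fraction statistics of a random number. We establish the analogous property for explicit algebraic power series over finite fields. A root of $t^3(X^4+X^3+X^2)+t^2X+1$ in $\bF_2((1/t))$ has a normal continued fraction, and its L\'evy constant takes the almost sure value. The same holds for a set of density one in a fixed quartic extension of $\bF_q(t)$, for every even $q$, and degree four is the least possible. Over every finite field there is an algebraic series with a normal continued fraction.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $Q_n$ be the denominator of the $n$-th convergent of an irrational real number. When $(\log Q_n)/n$ converges, its limit is the L\'evy constant of this number. Almost every real number has L\'evy constant $\pi^2/(12\log 2)$, and each block of its partial quotients occurs with the frequency given by the Gauss measure. Bugeaud, Kim and Lee \cite{BKL} showed that every possible L\'evy constant, including the almost sure one, is attained by a periodic or Sturmian continued fraction. Such numbers are quadratic or transcendental \cite{ADQZ}. Algebraic numbers of degree at least three are expected to obey both almost sure laws, but this has been proved for none of them. On the growth of $Q_n$, one only knows that $\log\log Q_n\ll n^{2/3+\veps}$; see \cite{AB}.

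We study the same question for power series. Let $\bF_q$ be a finite field of characteristic $p$, and set
$$
A=\bF_q[t],\qquad k=\bF_q(t),\qquad k_\infty=\bF_q((1/t)).
$$
An element $\xi$ of $k_\infty\setminus k$ has an expansion $[a_0;a_1,a_2,\ldots]$, where $a_1,a_2,\ldots$ are nonconstant polynomials. With $Q_n$ the denominator of its $n$-th convergent, its \emph{L\'evy constant} is
$$
\cL(\xi)=\lim_{n\to\infty}\frac1n\deg Q_n,
$$
if this limit exists. We call $\xi$ \emph{normal} if every block $(B_1,\ldots,B_r)$ of nonconstant polynomials occurs in $(a_n)_{n\ge1}$ with frequency $q^{-2(\deg B_1+\cdots+\deg B_r)}$. Almost every $\xi$ is normal and has $\cL(\xi)=q/(q-1)$; see \cite{BN}.

Many algebraic series are known to violate these laws. Mahler \cite{Ma} found some which are very well approximable. Baum and Sweet \cite{BS} found a cubic one with bounded partial quotients. Further expansions were determined by Mills and Robbins \cite{MR}, Buck and Robbins \cite{BR}, and many others; see \cite{La,Sc}. Bugeaud and Han \cite{BH} proved that the Thue--Morse continued fractions over $\bF_2[t]$ are quartic. All these expansions are highly structured. As far as we know, no algebraic series has been shown to be normal.

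\begin{thm}\label{thm1}
Let $q=2$ and $F=\sum_{n\ge0}t^{-4^n}$. The series $\beta=F^3+F$, which satisfies
$$
t^3(\beta^4+\beta^3+\beta^2)+t^2\beta+1=0,
$$
is normal and has L\'evy constant $2$.
\end{thm}

This behaviour turns out to be the rule in the field $k(F)$. For arbitrary $q$, set
$$
F=\sum_{n\ge0}t^{-p^{2n}},\qquad\text{so that}\qquad F^{p^2}-F+1/t=0\quad\text{and}\quad [k(F):k]=p^2.
$$
For $u$ in $k^*$, let $Z(u)$ be the set of its zeros and poles in $\overline{\bF}_q^{\,*}$. We call $u$ \emph{admissible} if it has a simple zero or pole $\omega$ in $Z(u)$ such that
\begin{enumerate}
\item[(A1)] $\bF_p(\omega^{p^2-1})=\bF_q(\omega)$;
\item[(A2)] if $\omega'\in Z(u)$ and $(\omega')^{p^2-1}$ is conjugate to $\omega^{p^2-1}$ over $\bF_p$, then $\omega'$ is conjugate to $\omega$ over $\bF_q$.
\end{enumerate}
Here is our main theorem.

\begin{thm}\label{thm2}
\begin{enumerate}
\item[(a)] Let $p=2$ and $\beta=b_0+b_1F+b_2F^2+b_3F^3$, with $b_0,\ldots,b_3$ in $k$. If
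\begin{equation}\label{eq:u}
u=\frac{b_1^2+b_2b_3+b_3^2/t}{b_2^2+b_1b_3}
\end{equation}
is defined and admissible, then $\beta$ is normal and $\cL(\beta)=q/(q-1)$.
\item[(b)] Among the quadruples $(b_0,\ldots,b_3)$ of polynomials of degree less than $N$, the proportion which satisfy the hypothesis of {\rm(a)} tends to $1$ as $N$ tends to infinity.
\item[(c)] If $p$ is odd and $u$ is admissible, then $F+uF^p$ is normal.
\end{enumerate}
\end{thm}

Theorem \ref{thm1} is the case $u=(t+1)/t$. Some hypothesis on $u$ is needed. Squares are never normal. Neither is $F^7$ for $q=2$, since it lies in $t^{-1}\bF_2((t^{-3}))$; here $u=(t^3+1)/t^2$, and its simple zero $1$ violates (A2). The series in (c) have irrationality exponent at least $p$, hence no finite L\'evy constant. We do not know whether an algebraic series in odd characteristic can obey both laws.

Two consequences deserve to be singled out.

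\begin{coro}\label{cor1}
Over every finite field there is a normal algebraic series. For even $q$, the least degree of such a series is four.
\end{coro}

\begin{coro}\label{cor2}
There is a $2$-automatic sequence $(c_n)_{n\ge1}$ over $\bF_2$ whose Hankel determinants $H_n=\det(c_{i+j-1})_{1\le i,j\le n}$ form a binary sequence which is normal in the sense of Borel.
\end{coro}

The starting point of the proof is the folding of continued fractions of lacunary series \cite{Sh,PS}. For our series, each new stretch of the expansion is a mirror image of the preceding part, transformed by a Hecke correspondence. The successive transformations form a random walk on a space of lattices, and we have to identify its stationary measures. In characteristic zero such measures were classified by Benoist and Quint \cite{BQ}, whose method was applied by Simmons and Weiss \cite{SW} to continued fractions of random points of fractals. These results do not cover positive characteristic, where closed subfields produce additional subgroups and measures \cite{Pi,ELM}. We prove the statement we need directly, using the fact that our measures are also invariant under the geodesic flow.

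Section \ref{sec:walk} contains three estimates on random walks and entropy, and Section \ref{sec:rigid} the rigidity statement. In Section \ref{sec:fold} we derive a criterion for normality, which is applied in Section \ref{sec:proof}.

\section{Random walks on a space of lattices}\label{sec:walk}

For a place $w$ of $k$, let $k_w$ be the completion, $\mathcal O_w$ its valuation ring and $|\cdot|_w$ the normalized absolute value. Vectors and matrices carry the maximum norm. The group $G_w=\PGL_2(k_w)$ acts on the Bruhat--Tits tree $\cT_w$, whose vertices are the balls of $k_w$ and whose boundary is $\bP^1(k_w)$. The stabilizer of the vertex $o_w=\mathcal O_w$ is $K_w=\PGL_2(\mathcal O_w)$. We write $G_w^+$ for the image of $\SL_2(k_w)$ in $G_w$, and
$$
\bn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\bn^-(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad
\bd(z)=\begin{pmatrix}z&0\\0&1\end{pmatrix}.
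$$

Fix a finite set $S$ of finite places, and let $A_S$ be the ring of elements of $k$ without poles outside $S\cup\{\infty\}$. For the groups $G$ and $K$, a set of places used as an index denotes the product over this set. Put
$$
G=G_\infty\times G_S,\quad K=K_\infty\times K_S,\quad \Lambda=\PGL_2(A_S),\quad X=\Lambda\backslash G .
$$
The group $G_S$ acts freely on $X$ and commutes with the element $\ba=\bd(1/t)$ of $G_\infty$. We write $\mu h$ for the image of a measure $\mu$ under $x\mapsto xh$, and $\mu*\nu=\int\mu h\,d\nu(h)$. We call $\mu$ \emph{$\nu$-stationary} if $\mu*\nu=\mu$.

\begin{defn}\label{def:large}
A subgroup $\Gamma$ of $G_S$ is \emph{large} if there are a partition $S=S_0\cup S_1$ and a place $v$ in $S_1$ with the following properties.
\begin{enumerate}
\item[(L1)] For $w$ in $S_0$, the projection of $\Gamma$ to $G_w$ is bounded.
\item[(L2)] For $w$ in $S_1$, it contains a hyperbolic element and has no finite orbit in $\bP^1(k_w)$.
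\item[(L3)] Let $v\in S'\subset S_1$, and let $E$ be a closed subfield of the ring $\prod_{w\in S'}k_w$, with the same unit. If $E$ contains $(\Tr\,\gamma)^2/\det\gamma$ for every $\gamma$ in $\Gamma$, then $S'=\{v\}$ and $E=k_v$.
\end{enumerate}
\end{defn}

In this section and the next, $\nu$ is a finitely supported probability measure on $G_S$, and the semigroup generated by its support is a large group $\Gamma$. Let $s_1,s_2,\ldots$ be independent with law $\nu$, and let $g_n=s_1\cdots s_n$. For $w$ in $S_1$, we use three classical consequences of (L2). The first two belong to Furstenberg's theory, presented over arbitrary local fields in \cite[Chapter 4]{BQb}. The third is the bound for the spectral radius on a nonamenable group \cite{DG}.
\begin{enumerate}
\item[(F1)] The quantity $\frac1n\bE\log\bigl(\|\eta g_n\|_w\|\eta\|_w^{-1}|\det g_n|_w^{-1/2}\bigr)$ tends to a positive limit, uniformly in the nonzero row vector $\eta$.
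\item[(F2)] Almost surely, $g_no_w$ tends with positive linear speed to a point $\zeta_w$ of $\bP^1(k_w)$, and stays within distance $o(n)$ of the ray $[o_w,\zeta_w)$. The law $\pi$ of $\zeta=(\zeta_w)_{w\in S_1}$ has nonatomic marginals and $\Gamma$-invariant support.
\item[(F3)] For some $c>0$, the probability that $g_no_w$ is any given vertex is $O(e^{-cn})$.
\end{enumerate}

For a row vector $\eta$ with coprime entries in $A$ and for $g$ in $G$, set
$$
\langle\eta g\rangle=\prod_{w\in S\cup\{\infty\}}\|\eta g_w\|_w\,|\det g_w|_w^{-1/2},
\qquad \Delta(\Lambda g)=\max_\eta\,\langle\eta g\rangle^{-1}.
$$
The function $\Delta$ is $K$-invariant, and it is proper by Mahler's criterion. The product formula gives
\begin{equation}\label{eq:two}
\langle\eta g\rangle\langle\eta' g\rangle\ge1\quad\text{if $\eta$ and $\eta'$ are not proportional.}
\end{equation}
The first lemma follows Eskin and Margulis \cite{EM}.

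\begin{lem}\label{lem:margulis}
There are $N\ge1$, $\delta>0$, $\vartheta<1$ and $c$ such that
$$
\bE\,\Delta(xg_N)^\delta\le\vartheta\Delta(x)^\delta+c\qquad\text{for all $x$ in $X$.}
$$
\end{lem}

\begin{proof}
By (F1) and (L1), there is an $N$ with $\bE\log(\langle\eta gg_N\rangle/\langle\eta g\rangle)\ge1$ for all $\eta$ and $g$. These logarithms are uniformly bounded. Expanding at $\delta=0$, we get $\bE\langle\eta gg_N\rangle^{-\delta}\le\vartheta\langle\eta g\rangle^{-\delta}$ for some $\delta>0$ and $\vartheta<1$. If $\Delta(x)$ is large, \eqref{eq:two} shows that the same $\eta$ realizes the maximum at $x$ and at $xg_N$. The constant $c$ takes care of the other points.
\end{proof}

We represent each element $\lambda$ of $\Lambda$ by a matrix with coprime entries in $A$. The largest degree of its entries is called the degree of $\lambda$. It equals $\frac12\sum_w\deg(w)\,d(o_w,\lambda o_w)$. If $\eta=(\eta_1,\eta_2)$, then $\eta^\perp$ denotes the column vector with entries $-\eta_2,\eta_1$.

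\begin{lem}\label{lem:count}
There is a constant $c_0$ with the following property. Let $\Sigma\subset\Lambda$ consist of elements of degree at most $N$, where $N\ge1$. Assume that, for some $w$ in $S\cup\{\infty\}$ and some $g$ in $\GL_2(k_w)$, all the matrices $g^{-1}\lambda g$, $\lambda\in\Sigma$, have norm at most $q^N$ and lower left entry of absolute value at most $q^{-c_0N}$. Then there are a vector $\eta$ and a partition of $\Sigma$ into $O(N^{c_0})$ classes such that two matrices of the same class differ by an element of $A\,\eta^\perp\eta$.
\end{lem}

\begin{proof}
The $k$-algebra $B$ generated by $\Sigma$ is spanned by products of at most three elements. The determinant of four such products, viewed as vectors of $k^4$, is a polynomial of degree at most $12N$. Conjugating by $g$, we see that its absolute value at $w$ is at most $q^{(11-c_0)N}$. If $c_0\ge24$, it must vanish. Thus $B\ne M_2(k)$. The radical of $B$ is then zero or a line $k\eta^\perp\eta$, and the quotient by the radical is $k$, $k\times k$ or a quadratic field. In this quotient, the image of an element of $\Sigma$ is a unit outside $S\cup\{\infty\}$, and its remaining valuations are $O(N)$. These valuations determine it up to at most $q^2$ constant factors. Hence there are $O(N^{2|S|+2})$ images.
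\end{proof}

The next lemma adapts an argument of Bourgain and Lindenstrauss \cite{BL}.

\begin{lem}\label{lem:entropy}
Let $\mu$ be an $\ba$-invariant, $\nu$-stationary probability measure on $X$. Then almost every $\ba$-ergodic component of $\mu$ has positive entropy.
\end{lem}

\begin{proof}
By uniqueness of the ergodic decomposition, the distribution of the components is $\nu$-stationary. Since $G_S$ preserves entropy, the part of $\mu$ formed by the components of entropy zero is again stationary. It therefore suffices to prove that $\mu$ has positive entropy.

Let $B_T=\ba^TK\ba^{-T}\cap\ba^{-T}K\ba^T$, and let $z=\Lambda g$, with $g$ in a fixed compact set. Suppose that $xh=zb$ and $xh'=zb'$, where $h,h'$ are possible values of $g_n$ and $b,b'\in B_T$. Then $\lambda=gbh^{-1}h'(b')^{-1}g^{-1}$ belongs to $\Lambda$ and has degree $O(n)$. At the place $\infty$, the off-diagonal entries of $g^{-1}\lambda g$ have absolute value at most $q^{O(n)-T}$. Take for $n$ the integer part of a small multiple of $T$, so that Lemma \ref{lem:count} applies to these elements $\lambda$. A nilpotent matrix with small off-diagonal entries has only small entries, while a nonzero matrix over $A$ has norm at least $1$. Each class thus has a single element. Since $h$, $b$ and $\lambda$ determine $h'o_v$, we infer from (F3) that $xg_n\in zB_T$ with probability $O(n^{c_0}e^{-cn})$, uniformly in $x$. By stationarity,
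\begin{equation}\label{eq:bowen}
\mu(zB_T)\le e^{-c'T}
\end{equation}
for large $T$, where $c'>0$ does not depend on the compact set.

Let $\Omega$ be compact and $K$-invariant, with $\mu(\Omega)>1-\veps$. Let $C$ be the product of $K_S$ and a principal congruence subgroup of $K_\infty$, so deep that the group generated by $C$ and $\ba^{\pm1}C\ba^{\mp1}$ acts freely on $\Omega$. Partition $X$ into the $C$-orbits in $\Omega$ and the set $X\setminus\Omega$. Consider the points of $\Omega$ with a given itinerary during the times $-T,\ldots,T$, of which $s$ are spent outside $\Omega$. They are covered by $q^s$ orbits of $\bigcap_{|j|\le T}\ba^jC\ba^{-j}$. Indeed, adding one time splits each orbit into at most $q$ pieces, and at a time spent in $\Omega$ the itinerary selects one of them.

If $\mu$ had entropy zero, the Shannon--McMillan theorem and Markov's inequality would therefore cover half of the measure by $e^{o(T)}q^{30\veps T}$ sets $zB_T$ with $z$ in $\Omega$. For small $\veps$ this contradicts \eqref{eq:bowen}.
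\end{proof}

Let $\rho$ be a probability measure on $X$, and $\tilde\rho$ its $\Lambda$-invariant lift to $G$. For compact open subgroups $C'\subset C$ of $G$, set
$$
H_\rho(C'|C)=\int_X\log\frac{\tilde\rho(gC)}{\tilde\rho(gC')}\,d\rho(\Lambda g).
$$
This is the mean Shannon entropy of the partition of $gC$ into cosets of $C'$. Consequently it lies between $0$ and $\log[C:C']$, it is additive along chains of subgroups, and
\begin{equation}\label{eq:mono}
H_\rho(C'\cap D|D)\le H_\rho(C'|C)\quad\text{for every open subgroup $D$ of $C$.}
\end{equation}
We also have $H_{\rho h}(C'|C)=H_\rho(hC'h^{-1}|hCh^{-1})$.

\begin{lem}\label{lem:path}
Let $\rho$ be $\ba$-ergodic with positive entropy, and let $w\in S$. For a vertex $y$ of $\cT_w$, let $K^y$ be its stabilizer in $K$. Then
$$
\liminf_{d(o_w,y)\to\infty}\ \frac{H_\rho(K^y|K)}{d(o_w,y)}>0 .
$$
\end{lem}

\begin{proof}
Assume that the ratio tends to $0$ along a sequence of vertices $y$. Let $T$ be the integer part of a small fixed multiple of $d(o_w,y)$. By Markov's inequality, there is a union $W$ of $e^{o(T)}$ orbits of $K^y$, contained in a fixed compact set, with $\rho(W)>4/5$. The function $\log\Delta(x\ba)-\log\Delta(x)$ is bounded, so the ergodic theorem and recurrence give $\log\Delta(x\ba^j)=o(j)$ almost everywhere. Hence there is a set $W'$ of measure at least $1/2$ on which
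$$
x\in W,\qquad x\ba^T\in W,\qquad \max_{0\le j\le T}\Delta(x\ba^j)=e^{o(T)} .
$$

Fix $x=\Lambda g$ in $W'$, with $g_\infty$ bounded and $g_S\in K_S$. Let $x'=xh$ satisfy $x'\ba^T=x\ba^Th'$, with $h,h'$ in $K^y$. Then
$$
\lambda=g\,h\,\ba^T(h')^{-1}\ba^{-T}g^{-1}
$$
is an element of $\PGL_2(A)$ of degree at most $T+O(1)$ which fixes $g_wy$. It determines $h$ modulo $K\cap\ba^TK\ba^{-T}$. By the choice of $T$, Lemma \ref{lem:count} applies at the place $w$. If two of these matrices differ by $P\eta^\perp\eta$, then, since $\|g^{-1}\lambda g\ba^T\|_\infty=1$,
$$
1\ge\|Pg^{-1}\eta^\perp\eta g\ba^T\|_\infty
=|P|_\infty\langle\eta g\rangle\langle\eta g\ba^T\rangle q^{-T/2}
=|P|_\infty\min_{0\le j\le T}\langle\eta g\ba^j\rangle^2 .
$$
The last equality holds because $j\mapsto\log_q\langle\eta g\ba^j\rangle$ is convex with slopes $\pm1/2$. Thus $|P|_\infty\le e^{o(T)}$, and there are only $e^{o(T)}$ possible elements $\lambda$.

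It follows that $W'$ is covered by $e^{o(T)}$ orbits of $K\cap\ba^TK\ba^{-T}$. Take a finite partition of $X$ into sets invariant under a principal congruence subgroup $C$ of $K$. Each of these orbits has at most $[K:C]^2$ itineraries during the times $0,\ldots,T$. By the Shannon--McMillan theorem, the partition has entropy zero. Such partitions generate the Borel $\sigma$-algebra, a contradiction.
\end{proof}

\section{Any invariant stationary measure is uniform}\label{sec:rigid}

Let $M$ be the diagonal subgroup of $K_\infty$. We set
$$
Y=X/MK_S=\PGL_2(A)\backslash G_\infty/M,
$$
and let $m$ be the probability measure on $Y$ induced by Haar measure. A probability measure $\mu$ on $X$ is called \emph{uniform} if $\mu h$ projects to $m$ for every $h$ in $G_S$.

\begin{prop}\label{prop:rigid}
Every $\ba$-invariant, $\nu$-stationary probability measure $\mu$ on $X$ is uniform.
\end{prop}

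For an $\ba$-ergodic measure $\rho$, let $L_\rho$ be its stabilizer in $G_{S_1}$. For $\zeta$ in $\prod_{w\in S_1}\bP^1(k_w)$, let $U_\zeta$ be the product of the unipotent subgroups fixing the points $\zeta_w$. We say that a closed subgroup $L$ of $G_{S_1}$ is \emph{rich at $\zeta$} if, for each $w$ in $S_1$, the group $L\cap U_\zeta$ has unbounded projection to $G_w$ and contains a compact subgroup with infinite projection to $G_w$.

The next lemma produces invariance from entropy. The use of ergodicity in its first step goes back to Rudolph \cite{Ru} and to Katok and Spatzier \cite{KS}.

\begin{lem}\label{lem:rich}
For almost every ergodic component $\rho$ of $\mu$, the group $L_\rho$ is rich at $\pi$-almost every point.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $N$ be a compact subgroup of $G_{S_1}$. As $N$ acts freely, the conditional measure of $\rho$ on $xN$ is the image of a probability measure $m_x$ on $N$, and $m_{xh}=h^{-1}m_x$ whenever $x$ and $xh$ lie in a suitable set of full measure. Since $\ba$ commutes with $N$, we have $m_{x\ba}=m_x$. By ergodicity, $m_x$ is almost everywhere equal to one measure $m_*$. Then $h^{-1}m_*=m_*$ for $m_*$-almost every $h$, so $m_*$ is the Haar measure of a closed subgroup of $N$. From $\rho=\rho*m_*$ we see that this subgroup lies in $L_\rho$. Therefore
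\begin{equation}\label{eq:mackey}
\text{$m_x$ is supported on $L_\rho\cap N$ for $\rho$-almost every $x$.}
\end{equation}

\emph{Step 2.} The distribution of the ergodic components is stationary. Hence there is a stationary process $(\rho_n,s_n)_{n\in\bZ}$ in which $\rho=\rho_0$ has this distribution, $\rho_n=\rho_{n-1}s_n$, the $s_n$ are independent with law $\nu$, and $(s_n)_{n\ge1}$ is independent of $\rho$. Define $g_n$ for all $n$ in $\bZ$ by $g_0=1$ and $g_n=g_{n-1}s_n$. The limit point $\zeta$ of (F2) is independent of $\rho$. It is thus enough to show that $L=L_\rho$ is almost surely rich at $\zeta$.

Put $N=\bigcap_{n\ge0}g_nK_{S_1}g_n^{-1}$. We claim that $N\subset U_\zeta$ almost surely. An element of $G_w$ which fixes all the vertices $g_no_w$, $n\ge0$, fixes $\zeta_w$. If it is not unipotent, it is diagonalizable, and its fixed vertices lie within bounded distance of a line. But every finite word in the support of $\nu$ occurs in $(s_n)_{n\ge1}$. So the trajectory contains a translate of every finite subset of $\Gamma o_w$. By (L2), these subsets do not stay within a bounded distance of lines. This proves the claim.

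\emph{Step 3.} Fix $w$ in $S_1$. We show that $L\cap N$ almost surely has infinite projection to $G_w$. The opposite event is shift invariant, because $N$ has finite index in $\bigcap_{n\ge1}g_nK_{S_1}g_n^{-1}$. Suppose that it has positive probability, and condition on it. The process remains stationary.

By (L1), there are arbitrarily small open subgroups $C_0$ of $K_\infty\times K_{S_0}$ normalized by $\Gamma$. For $C=C_0\times K_{S_1}$ and an interval $I$ of integers, put $C_I=\bigcap_{n\in I}g_nCg_n^{-1}$. By additivity and stationarity,
$$
\Phi_C(R):=\bE H_\rho(C_{[-R,0]}|C)=\sum_{i=0}^{R-1}\bE H_\rho(C_{[-1,i]}|C_{[0,i]}).
$$
By \eqref{eq:mono}, the terms decrease to a limit $\kappa$. If $C'\subset C$ is another group of the same type, then $|\Phi_C(R)-\Phi_{C'}(R)|\le\log[C:C']$. Thus $\kappa$ does not depend on $C$.

Fix $C$ and $R$, and set
$$
y=g_{-R}o_w,\qquad P=C_{[-R,0]},\qquad Q=C\cap K^y,\qquad D=C'_{[0,i]} .
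$$
Then $P\subset Q$ and $P\cap D=C'_{[-R,i]}$. The quantity $\bE H_\rho(P\cap D|D)$ is a sum of $R$ terms, each at least $\kappa$. By \eqref{eq:mono}, we have $H_\rho(P\cap D|Q\cap D)\le H_\rho(P|Q)$. Using additivity, we obtain
\begin{equation}\label{eq:loss}
\bE H_\rho(Q\cap D|D)\ge \bE H_\rho(Q|C)-\bigl(\Phi_C(R)-R\kappa\bigr).
\end{equation}
The term in parentheses is $o(R)$. Moreover, $H_\rho(Q|C)\ge H_\rho(K^y|K)-\log[K:C]$, and $d(o_w,y)/R$ almost surely has a positive limit. By Lemmas \ref{lem:entropy} and \ref{lem:path} and Fatou's lemma, the right-hand side of \eqref{eq:loss} is at least $cR$ for some $c>0$ and all large $R$.

Now let $i$ tend to infinity and let $C'$ decrease to $K_{S_1}$. Then $D$ decreases to $N$, and it eventually acts freely at any given point. By the martingale theorem, $H_\rho(Q\cap D|D)$ tends to the mean entropy, for the measures $m_x$, of the partition of $N$ into cosets of $Q\cap N$. With \eqref{eq:mackey}, this gives
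$$
\bE\log\#\bigl((L\cap N)y\bigr)\ge cR .
$$
The logarithm is $O(R)$ uniformly, and by assumption it is almost surely bounded in $R$. So its expectation is $o(R)$, a contradiction.

\emph{Step 4.} Let $\phi$ be the supremum of $\|l_w-1\|_w$ over $l$ in $L\cap U_\zeta$, where $l_w$ is represented by a unipotent matrix. By Step 3, $\phi>0$. Shifting the process $n$ times replaces $l$ by $g_n^{-1}lg_n$. By (F2), this conjugation contracts bounded subsets of $U_{\zeta_w}$ to the identity. If $\phi$ is finite, its shifts therefore tend to $0$. By Poincar\'e recurrence, $\phi$ is almost surely infinite.
\end{proof}

\begin{lem}\label{lem:group}
A closed subgroup $L$ of $G_{S_1}$ which is rich at $\pi$-almost every point contains $G_v^+$.
\end{lem}

\begin{proof}
Let $\bk=\prod_{w\in S_1}k_w$. A group is never a finite union of subgroups of infinite index. Hence, if $L$ is rich at $\zeta$, then $L\cap U_\zeta$ contains elements which are arbitrarily large at all places at once. Take two such points which differ at every place. The product of two corresponding large unipotent elements is hyperbolic at every place. After a conjugation, we may thus assume that $L$ contains $\bd(z)$, with $|z_w|_w<1$ for every $w$. The ring $\bk$ is a finite-dimensional algebra over $E_0=\bF_p((z))$. The closed groups
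$$
V=\{x\in\bk:\bn(x)\in L\},\qquad V'=\{y\in\bk:\bn^-(y)\in L\}
$$
are stable under multiplication by $z^{\pm1}$, so they are vector spaces over $E_0$.

We claim that
\begin{equation}\label{eq:product}
\text{if $\bn^-(y)\bd(s)\bn(x)\in L$ is close to $1$, then $x\in V$ and $y\in V'$.}
\end{equation}
Suppose that $x\notin V$ for a sequence of such elements tending to $1$. Multiplying on the right by elements of $\bn(V)$, we may assume that $x$ lies in a fixed complement of $V$. Conjugate by the negative power of $\bd(z)$ which brings $x$ to size about $1$, for a norm over $E_0$. This makes $y$ smaller still. A subsequence converges to an element $\bn(x_*)$ of $L$, with $x_*$ nonzero and in the complement. This is absurd. The argument for $y$ is symmetric.

Choose $\zeta$ with no coordinate equal to $0$ or $\infty$, at which $L$ is rich. For each $w$, the group $L\cap U_\zeta$ has elements arbitrarily close to $1$ which are nontrivial at $w$. By \eqref{eq:product}, $V$ and $V'$ have nonzero projection to every $k_w$. Since $E_0$ is infinite, both contain invertible elements of $\bk$. After a diagonal conjugation, $1\in V'$.

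Let $x\in V$, $y\in V'$, and let $\veps\in E_0^*$ be small. Applying \eqref{eq:product} to $\bn(\veps x)\bn^-(\veps y)$, we get $x/(1+\veps^2xy)\in V$ and $y/(1+\veps^2xy)\in V'$. Subtracting $x$ and $y$ respectively, dividing by $\veps^2$ and letting $\veps$ tend to $0$, we find that
$$
x^2y\in V,\qquad xy^2\in V'.
$$
Taking $y=1$ gives $V\subset V'$. Taking $x$ invertible gives $\dim V'\le\dim V$. Thus $V=V'$. Let $B$ be the $E_0$-algebra generated by the squares of the elements of $V$. Then $V$ is a $B$-module containing $B$, and $B$ is a product of local fields. Let $e$ be the primitive idempotent of $B$ with $e_v=1$, let $S'$ be its support, and put $E=eV$.

We check that $E$ is a field. If $p$ is odd, the identity $2x=(x+1)^2-x^2-1$ gives $V=B$. If $p=2$, the squares of the elements of $E$ form a vector space over $(eB)^2$, lying between $(eB)^2$ and $eB$. Since $[eB:(eB)^2]=2$, it is one of these two fields. Squaring is an injective ring homomorphism, so $E$ is a field.

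Let $l$ in $L$ be represented by a matrix with first column $(a,c)$. For small $\veps$ in $E$, apply \eqref{eq:product} to $l\,\bn(\veps)l^{-1}$. This gives
$$
\frac{\veps c^2}{\det l-\veps ac}\in E .
$$
Dividing by $\veps$ and passing to the limit, we get $ec^2/\det l\in E$. If $ec\ne0$, we then get $eac/\det l\in E$. In both cases, the $S'$-component of $l(\infty)$ lies in $\bP^1(E)$. Taking $l$ in $L\cap U_\zeta$ large at all places, we deduce that the $S'$-component of almost every $\zeta$ lies in $\bP^1(E)$.

Thus $\bP^1(E)$ contains the projection of the support of $\pi$, which is infinite and $\Gamma$-invariant. A projective transformation is determined by three points, so the projection of $\Gamma$ lies in $\PGL_2(E)$. By (L3), $S'=\{v\}$ and $E=k_v$. Hence $L$ contains $\bn(k_v)$ and $\bn^-(k_v)$, which generate $G_v^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
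By Lemmas \ref{lem:rich} and \ref{lem:group}, $\mu$ is $G_v^+$-invariant. For a closed normal unimodular subgroup of $G$, left and right invariance of a Radon measure on $G$ are equivalent. The lift $\tilde\mu$ is therefore left invariant under the closure of $\Lambda G_v^+$. Since $A_S+k_v$ is dense in $\prod_{w\in S\cup\{\infty\}}k_w$, this closure contains all elementary matrices, hence $G_\infty^+$. So every $\mu h$ is invariant under $G_\infty^+$ and $\ba$. As $G_\infty=G_\infty^+M\ba^{\bZ}$, its average over $M$ is $G_\infty$-invariant, and it projects to $m$.
\end{proof}

\section{Any folded series is normal}\label{sec:fold}

Let $\xi\in k_\infty\setminus k$. For $j$ in $\bZ$, let $y_j=y_j(\xi)$ be the ball of centre $\xi$ and radius $q^{-j}$. Thus $y_j=\bn(\xi)\ba^jo_\infty$. We put $x_j=\Lambda(\bn(\xi)\ba^j,1)$.

\begin{defn}\label{def:fold}
The series $\xi$ is \emph{folded} if there are a set $S$, elements $\gamma_n$ of $\Lambda$, integers $\ell_n=\ell p^n+O(1)$ with $\ell>0$, and a constant $c$ with the following properties, for large $n$.
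\begin{enumerate}
\item[(R1)] $\gamma_ny_{\ell_n-j}=y_j$ for $c\le j\le\ell_n/2$.
\item[(R2)] If $p$ is odd, then some element of $k$ with denominator of degree at most $\ell_n/2+c$ lies in $y_j$ for all $j\le\ell_{n+1}/2$.
\item[(R3)] There is a periodic sequence $(\bar\gamma_n)$ of elements of finite order of $G_S$, generating a large group, such that $\bar\gamma_n^{-1}\gamma_n$ tends to $1$ in $G_S$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:fold}
A folded series is normal. If $p=2$, its L\'evy constant is $q/(q-1)$.
\end{prop}

Let $\xi$ be folded. Viewing $\gamma_n$ in $G_S$, we set
$$
\nu_n=\tfrac12(\delta_1+\delta_{\gamma_n}),\qquad \nu_{i,n}=\nu_i*\cdots*\nu_{n-1}.
$$
Define $\bar\nu_n$ in the same way from $\bar\gamma_n$, and let $r$ be a period of $(\bar\gamma_n)$. Each measure $\bar\nu_n*\cdots*\bar\nu_{n+r-1}$ charges $1$ and all the $\bar\gamma_i$, so Sections \ref{sec:walk} and \ref{sec:rigid} apply to it. Since $\Delta$ is $K$-invariant, the inequality of Lemma \ref{lem:margulis} also holds for $\nu_{i,i+Nr}$ when $i$ is a large multiple of $r$.

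The map $g\mapsto(g\ba^io_\infty)_{i\in\bZ}$ identifies $Y$ with the space of parametrized geodesics of $\cT_\infty$ modulo $\PGL_2(A)$. Let $f_0$ be a compactly supported, locally constant function on $Y$, invariant under time reversal, and let $h\in G_S$. We call $f(x)=f_0(xh)$ a \emph{test function}, and we write $m(f)=m(f_0)$.

\begin{lem}\label{lem:equi}
Let $f$ be a test function, $\Omega$ a compact subset of $X$, and $\veps>0$. There is a $T_0$ such that, for each $T\ge T_0$, there is an $l$ with
$$
\Bigl|\frac1T\sum_{j=0}^{T-1}\int f(x\ba^jh)\,d\nu_{i,n}(h)-m(f)\Bigr|\le\veps
$$
for all $x$ in $\Omega$, $i\ge T_0$ and $n\ge i+l$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples along which $T$ and $i$ tend to infinity, $n-i\ge T^2$, and $n$ is constant modulo $r$. Let $\nu=\bar\nu_n*\cdots*\bar\nu_{n+r-1}$. We have $\Delta(x\ba^j)=O(q^{T/2})$ for $0\le j<T$. By Lemma \ref{lem:margulis}, for each fixed $s\ge0$, the measures
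$$
\frac1T\sum_{j=0}^{T-1}\delta_{x\ba^j}*\nu_{i,n-sr}
$$
form a tight sequence. Along a subsequence they converge, for every $s$, to an $\ba$-invariant probability measure $\mu^{(s)}$, and $\mu^{(0)}=\mu^{(s)}*\nu^{*s}$. As $\nu$ charges $1$, the binomial expansion shows that $\nu^{*(s+1)}-\nu^{*s}$ tends to $0$ in total variation. So $\mu^{(0)}$ is $\nu$-stationary. By Proposition \ref{prop:rigid} it is uniform, a contradiction.
\end{proof}

Set
$$
\mu_n=\sum_{0\le j<\ell_n/2}\delta_{x_j},\qquad \sigma_{n+1}=\sum_{\ell_n\le j<\ell_{n+1}/2}\delta_{x_j}.
$$
Let $f$ be a test function. By (R1), there is a constant $c'$ such that
\begin{equation}\label{eq:mirror}
f(x_{\ell_n-j}h)=f(x_j\gamma_nh)\quad\text{for all $h$ in $G_S$ and $c'\le j\le\ell_n/2-c'$.}
\end{equation}
Thus $\mu_{n+1}$ and $2\mu_n*\nu_n+\sigma_{n+1}$ agree up to $O(1)$ on all the $G_S$-translates of $f$, uniformly. By iteration,
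\begin{equation}\label{eq:iterate}
2^{-n}\mu_n(f)=2^{-i_0}(\mu_{i_0}*\nu_{i_0,n})(f)+\sum_{i_0<i\le n}2^{-i}(\sigma_i*\nu_{i,n})(f)+O(2^{-i_0}).
\end{equation}

\begin{lem}\label{lem:levels}
There is a sequence $(D_n)$ tending to infinity such that $\mu_n(f)/D_n$ tends to $m(f)$ for every test function $f$. If $p=2$, one can take $D_n=\ell_n/2$.
\end{lem}

\begin{proof}
Suppose first that $p=2$. Then $\sigma_i$ has bounded mass, and the sum in \eqref{eq:iterate} is $O(2^{-i_0})$. We apply Lemma \ref{lem:equi} with $\Omega=\{x_0\}$ and $T=\lceil\ell_{i_0}/2\rceil$, and let first $n$, then $i_0$, tend to infinity.

Now let $p$ be odd. For $\ell_{i-1}\le j<\ell_i/2$, let $P/Q$ be the reduced fraction given by (R2) with $n=i-1$, and let $\eta=(Q,-P)$. Then
\begin{equation}\label{eq:cusp}
\langle\eta\,(\bn(\xi)\ba^j,h)\rangle=q^{\deg Q-j/2}\,\psi_i(h)\qquad\text{for $h$ in $G_S$,}
\end{equation}
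where $\psi_i(h)$ does not depend on $j$, $\psi_i(1)=1$, and $\deg Q-j/2\le c$.

Let $\Omega=\{\Delta\le\Delta_0\}$, with $\Delta_0>q^c$ large. By Lemma \ref{lem:margulis}, a walk with steps of laws $\nu_i,\nu_{i+1},\ldots$ almost surely meets $\Omega$, wherever it starts. By \eqref{eq:two}, at a point outside $\Omega$ the vector realizing $\Delta$ is unique up to scalars, and it still realizes $\Delta$ after one step.

Fix test functions $f$ and $f_*$, with $m(f_*)=1$. Take $T=i_0$ and $l$ as in Lemma \ref{lem:equi} for both of them. For $i>i_0$, cut the interval $[\ell_{i-1},\ell_i/2)$ into blocks of $T$ consecutive integers, discarding fewer than $T$ integers. For a block starting at $j$, place a particle of mass $2^{-i}T$ at $x_j$ at time $i$. Move all the particles by the same random steps. Up to $O(1)$, the right-hand side of \eqref{eq:iterate} is the expected sum of $\frac1T\sum_{j=0}^{T-1}f(x\ba^j)$ over their positions $x$ at time $n$, weighted by their masses.

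Let $\Omega'$ be compact. We claim that the particles which lie in $\Omega'$ at time $n$, and have not met $\Omega$ earlier, have total mass $O(1)$. If such a particle was placed at a time $i<n$, then $\eta$ realizes $\Delta$ at time $i$, by \eqref{eq:two}, and hence up to time $n$. So at time $n$ the quantity \eqref{eq:cusp} lies between two positive constants. The same is true if $i=n$. For each $i$ this leaves $O(1)$ values of $j$, which proves the claim.

Let $Z_n$ be the expected mass of the particles which have met $\Omega$ by time $n$. It tends to infinity, because $\sum_i2^{-i}p^i$ diverges. For the particles which have met $\Omega$ by time $n-l$, we use the Markov property at the first visit and Lemma \ref{lem:equi}. Any other particle which contributes at time $n$ was in a fixed compact set at time $\max\{n-l,i\}$. By the claim, these particles have mass $O(1)$. Hence
$$
|2^{-n}\mu_n(f)-Z_{n-l}\,m(f)|\le\veps Z_{n-l}+O(1),
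$$
and likewise for $f_*$. Since $\veps$ is arbitrary, $D_n=\mu_n(f_*)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fold}]
Let $f\ge0$ be a test function. Fix $l$, and let $\ell_n/2\le N<\ell_{n+1}/2$. Apply \eqref{eq:mirror} with the indices $n,n-1,\ldots,n-l$. We find $2^{l+1}$ disjoint intervals in $[0,\ell_{n+1}/2)$ on each of which $f(x_j)$ reproduces, forwards or backwards and apart from $O(1)$ terms, a sequence
$$
f(x_jh),\qquad 0\le j<\ell_{n-l}/2 .
$$
Here $h$ lies in a compact set depending only on $l$, so only finitely many test functions occur. The remaining indices come from boundedly many translates of the $\sigma_i$. They contribute $O(1)$, trivially if $p=2$ and by \eqref{eq:cusp} if $p$ is odd. Up to bounded errors, $[0,N)$ contains $s\ge2^l$ of these intervals and a part of at most one more. By Lemma \ref{lem:levels}, $\sum_{0\le j<N}f(x_j)/D_{n-l}$ lies between $s\,m(f)+o(1)$ and $(s+1)m(f)+o(1)$. Since $l$ is arbitrary,
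\begin{equation}\label{eq:ratio}
\frac{\sum_{0\le j<N}f(x_j)}{\sum_{0\le j<N}f'(x_j)}\longrightarrow\frac{m(f)}{m(f')}
\end{equation}
for all nonnegative test functions $f,f'$ with $m(f')>0$. If $p=2$, we also get
\begin{equation}\label{eq:mean}
\frac1N\sum_{0\le j<N}f(x_j)\longrightarrow m(f).
\end{equation}

We now use the coding of geodesics by continued fractions; see \cite{Pa}. For $j\ge0$, the vertex $y_j$ lies in $\PGL_2(A)o_\infty$ exactly when $j=2\deg Q_n$ for some $n$. In this case, $x_j$ is represented by the geodesic from $-[0;a_n,\ldots,a_1]$ to $[a_{n+1};a_{n+2},\ldots]$, passing through $o_\infty$ at time $0$. Among the geodesics through $o_\infty$ going from $\{|z|<1\}$ to $\{|z|>1\}$, this representative is unique up to multiplication by an element $c$ of $\bF_q^*$. Such a multiplication replaces a block $B=(B_1,B_2,\ldots)$ by its \emph{twist} $(cB_1,c^{-1}B_2,\ldots)$.

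So there is a test function $f'$ which counts the convergents. For each block $B$, there is also a test function $f$ which counts the occurrences of the twists of $B$ plus those of their mirror images. By ergodicity of the geodesic flow, \eqref{eq:mean} holds for almost every element of $k_\infty$. Hence \eqref{eq:ratio} shows that these blocks have the same total frequency in $\xi$ as in almost every series.

Let $\mathbf P$ be the Bernoulli measure describing the partial quotients of a random series. It is invariant under twists and under reversal. Let $\mathbf P'$ be a limit point of the empirical measures of $(a_n)$. Blocks of length one show that no mass escapes, so $\mathbf P'$ is a shift invariant probability measure. General blocks show that $\mathbf P'\le2(q-1)\mathbf P$. As $\mathbf P$ is ergodic, $\mathbf P'=\mathbf P$. Thus $\xi$ is normal. If $p=2$, then \eqref{eq:mean} for $f'$ shows that $\xi$ has the same L\'evy constant as almost every series.
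\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:proof}

By Proposition \ref{prop:fold}, parts (a) and (c) follow once the series in question are shown to be folded. We first construct the elements $\gamma_n$ for $F+uF^p$. In characteristic two they do not satisfy (L3), and we pass to $\beta$ by a conjugation and a square root.

Let $u$ be admissible, and let $v$ be the place of its distinguished zero or pole. Let $S_1$ be the set of places defined by $Z(u)$, and let $S$ be any finite set of finite places containing $S_1$ and the place $t$. Put $u_n=1$ for even $n$ and $u_n=u$ for odd $n$, and set
$$
\alpha=F+uF^p=\sum_{i\ge0}u_it^{-p^i},\qquad \alpha_n=\sum_{i=0}^nu_it^{-p^i},\qquad e_n=\alpha_{n+1}-\alpha_n .
$$
We define $\gamma_n$ in $\Lambda$ by
\begin{equation}\label{eq:gamma}
\gamma_n=1+\frac1{e_n}\begin{pmatrix}-\alpha_n&\alpha_n^2\\-1&\alpha_n\end{pmatrix},
\qquad\text{that is,}\qquad
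\frac1{\gamma_n(x)-\alpha_n}=\frac1{x-\alpha_n}-\frac1{e_n}.
\end{equation}

\begin{lem}\label{lem:alpha}
The series $\alpha$ satisfies {\rm(R1)} and {\rm(R2)}, with even integers $\ell_n$. The sequence $(\gamma_n)$ is asymptotic in $G_S$ to a periodic sequence $(\bar\gamma_n)$ of unipotent elements, which generate a group satisfying {\rm(L1)} and {\rm(L2)}. At the places of $S_1$ we have $\Tr(\bar\gamma_n\bar\gamma_{n+1}^{\pm1})=2\mp\theta_n$ for some $\theta_n$, and the conclusion of {\rm(L3)} holds for every field $E$ which contains $\theta_0$ and $\theta_1$.
\end{lem}

\begin{proof}
Write $|e_n|_\infty=q^{-m_n}$, so that $m_n=p^{n+1}+O(1)$, and put $\ell_n=2m_n$. For large $n$, the point $\alpha_{n+1}$ lies in $y_j$ for $j\le m_{n+1}$, which gives (R2). The map $\gamma_n$ fixes the vertex $y_{m_n}$ and sends $\alpha_{n+1}$ to $\infty$. Hence $\gamma_ny_{m_n+i}=y_{m_n-i}$ for $0\le i\le m_{n+1}-m_n$. This gives (R1).

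At the place $t$, the entries of $\gamma_n-1$ tend to $0$, except for the upper right one, which is $u_n^2t^{(p-2)p^n}/u_{n+1}+o(1)$. So $\gamma_n$ is asymptotic there to a periodic sequence generating a finite group.

At any other place $w$ of $S$, let $\omega_w$ be the root of unity in $k_w$ which is congruent to $t$. Then $t^{p^n}-\omega_w^{p^n}$ tends to $0$. Thus $e_n$ is asymptotic to the periodic sequence
$$
\bar e_n=u_{n+1}\omega_w^{-p^{n+1}} .
$$
In characteristic $p$, the partial sums of a periodic sequence are periodic. So $\alpha_n$ is asymptotic to a periodic sequence $\bar\alpha_n$ with $\bar\alpha_{n+1}-\bar\alpha_n=\bar e_n$. We define $\bar\gamma_n$ at $w$ by substituting these values in \eqref{eq:gamma}. If $w\notin S_1$, it lies in $K_w$. This proves (L1). A direct computation gives the formula for the trace, with $\theta_n=\bar e_n/\bar e_{n+1}$. In particular,
\begin{equation}\label{eq:theta}
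\theta_0=u\,\omega_w^{p(p-1)},\qquad \theta_0\theta_1=\omega_w^{p(p^2-1)} .
\end{equation}

Let $w\in S_1$. One of $|\theta_0|_w$, $|\theta_1|_w$ exceeds $1$, so the group contains a hyperbolic element. Any finite orbit is contained in its pair of fixed points $\{z,z'\}$. The only fixed point of $\bar\gamma_n$ is $\bar\alpha_n$, and $\bar\alpha_n\ne\bar\alpha_{n+1}$. So a finite orbit can exist only if $p=2$ and every $\bar\gamma_n$ exchanges $z$ and $z'$. Assume that this is so. Then $z,z'\ne\infty$, since $\bar\gamma_n(\infty)=\bar\alpha_{n+1}$ varies with $n$. By \eqref{eq:gamma},
$$
(z+z')\bar e_n=(z+\bar\alpha_n)(z'+\bar\alpha_n).
$$
Comparing this relation for $n$ and $n+1$, we get $(z+z')\bar e_{n+1}=\bar e_n^{\,2}$. A periodic solution of this recurrence has constant absolute value, contrary to $|u|_w\ne1$. This proves (L2).

Finally, let $E$ be a closed subfield of $\prod_{w\in S'}k_w$ containing $\theta_0$ and $\theta_1$, where $v\in S'\subset S_1$. By \eqref{eq:theta}, it contains the root of unity $(\omega_w^{p^2-1})_{w\in S'}$. Since $E$ is a field, all its coordinates have the same minimal polynomial over $\bF_p$. By (A2), $S'=\{v\}$. By (A1), $E$ contains the field of constants of $k_v$. It also contains $\theta_0$, of valuation $\pm1$. Hence $E=k_v$.
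\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(c)]
Since $p$ is odd and $(2+\theta_n)^2-(2-\theta_n)^2=8\theta_n$, Lemma \ref{lem:alpha} gives (L3). So $\alpha$ is folded.
\end{proof}

For the next lemma, let $p=2$, and let $\beta$ and $u$ be as in Theorem \ref{thm2}(a). We write $g^{(2)}$ for the matrix obtained by squaring the entries of $g$. The link between Riccati equations and $p$-th powers used below is classical; see \cite{La}.

\begin{lem}\label{lem:root}
There is an $h$ in $\PGL_2(k)$ with $h(\alpha)=\beta^2$. For every $n$ there is a $\gamma'_n$ in $\PGL_2(k)$ with $h\gamma_nh^{-1}=(\gamma_n')^{(2)}$.
\end{lem}

\begin{proof}
The conjugates of $F$ are the elements $F+c$, $c\in\bF_4$. For $z$ in $k(F)$, let $z_c$ be the corresponding conjugates. For $c\ne0$, put
$$
N_c(z)=(z_0+z_c)(z_d+z_{d+c}),\qquad\text{where }d\in\bF_4\setminus\{0,c\}.
$$
The ratios of the three quantities $N_c(z)$ are the cross-ratios of the four conjugates. Clearly $N_c(\alpha)=(c+uc^2)^2\ne0$.

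Put $s=b_1c+b_2c^2+b_3$ and $z=cF^2+c^2F$. Then $z^2+z=c^2/t$, and
$$
N_c(\beta)=(s+b_3z)(s+b_3z+b_3)=s^2+sb_3+b_3^2c^2/t=(b_2^2+b_1b_3)(c+uc^2).
$$
So the conjugates of $\alpha$ and those of $\beta^2$ have the same cross-ratios. The unique projective transformation $h$ which matches them is Galois invariant, hence defined over $k$.

As $u$ has a simple zero or pole, the derivation $x\mapsto x'=dx/du$ is defined on $k_\infty$. Its kernel is the field $k_\infty^2$ of squares. The set $\mathcal R=h^{-1}\bP^1(k_\infty^2)$ is the set of solutions of a Riccati equation over $k$, and it contains $\alpha$. Since $\alpha$ has degree four, it satisfies only one such equation. Let us compute it.

Put $z=t^{-2^{n+1}}$ and $Z=F^{2^{n+1}}$. Then $Z^4+Z=z$ and $Z'=z'=0$. The tail $x=\alpha-\alpha_n$ equals $u_{n+1}Z+u_{n+2}Z^2$. Thus $x'=Z$ for even $n$ and $x'=Z^2$ for odd $n$. In both cases, expanding $x^2$ gives
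$$
(1+u^3)x'=x^2+u^2x+u_{n+2}^2z .
$$
In the variable $W=1/x$, the equation of $\mathcal R$ is therefore
$$
(1+u^3)W'=1+u^2W+u_{n+2}^2zW^2 .
$$
By \eqref{eq:gamma}, $\gamma_n$ adds $\tau=1/(u_{n+1}z)$ to $W$. It preserves the equation, because
$$
(1+u^3)\tau'=u^2\tau+u_{n+2}^2z\tau^2 .
$$
Indeed, both sides equal $(1+u^3)/(u^2z)$ for even $n$, and both vanish for odd $n$. Hence $h\gamma_nh^{-1}$ preserves $\bP^1(k_\infty^2)$. So it is defined over $k\cap k_\infty^2=k^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(a)]
Choose $S$ so that $h\in\Lambda$. Then $\gamma_n'\in\Lambda$. There is an integer $j_0$ with $hy_j(\alpha)=y_{j+j_0}(\beta^2)$ for all large $j$. Squaring defines an injection of the vertices of $\cT_\infty$ which sends $y_j(\beta)$ to $y_{2j}(\beta^2)$ and intertwines $g$ with $g^{(2)}$. So (R1) for $\alpha$ gives (R1) for $\beta$, with the elements $\gamma_n'$ and the integers $\ell_n/2+j_0$.

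The map $g\mapsto g^{(2)}$ is a closed embedding of each $G_w$ into itself, compatible with squaring on $\bP^1(k_w)$. By Lemma \ref{lem:alpha}, $(\gamma'_n)$ is therefore asymptotic to a periodic sequence of involutions $\bar\gamma'_n$, which generate a group satisfying (L1) and (L2). The invariant $\Tr^2/\det$ takes the value $\theta_n^2$ at $\bar\gamma_n\bar\gamma_{n+1}$, hence the value $\theta_n$ at $\bar\gamma'_n\bar\gamma'_{n+1}$. So (L3) holds, and $\beta$ is folded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(b)]
Call two finite places different from $t$ equivalent if the elements $\omega_w^3$ are conjugate over $\bF_2$. Each class has at most $3\log_2q$ members. Only $O(q^{d/2})$ elements of $\bF_{q^d}$ have their cube in a proper subfield. So there is a family of pairwise inequivalent places $v$ satisfying (A1), with $\sum_vq^{-\deg v}=\infty$.

Let $U_1$ and $U_0$ be the numerator and the denominator in \eqref{eq:u}. For $v$ in this family, consider the event that $v(U_1)=1$, $v(U_0)=0$, and $U_0U_1$ is a unit at the other places equivalent to $v$. It implies that $u$ is admissible. If $b_3$ is a unit at $v$, then $U_1\equiv0$ determines $b_2$ modulo $v$. For this value,
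$$
b_3^2U_0\equiv b_1^4+b_1b_3^3+b_3^4/t^2,
$$
which vanishes for at most four residues $b_1$. For uniformly distributed residues, our event thus has probability $(1+o(1))q^{-\deg v}$ as $\deg v$ tends to infinity. By the Chinese remainder theorem, any finite number of these events are independent once $N$ is large. As the sum of their probabilities diverges, the assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\omega$ generate $\bF_{q^d}^*$, where $q^d>p^4$. The order of $\omega^{p^2-1}$ exceeds $q^{d/2}$, so it lies in no proper subfield. The minimal polynomial of $\omega$ over $\bF_q$ is thus admissible. Theorem \ref{thm2} now provides a normal algebraic series for every $q$, of degree at most four when $q$ is even.

Quadratic series have ultimately periodic expansions. If $\xi$ is cubic, then $1,\xi,\xi^p,\xi^{p+1}$ are linearly dependent over $k$, so $\xi=h(\xi^p)$ for some $h$ in $\PGL_2(k)$. The vertices $y_j(\xi)$ then eventually lie in $h\cT'$, where $\cT'$ is the subtree spanned by $\bP^1(k_\infty^p)$. The natural map
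$$
\PGL_2(\bF_q[t^p])\backslash\cT'\longrightarrow\PGL_2(A)\backslash\cT_\infty
$$
is a bijection between two rays, and $h$ commensurates $\PGL_2(A)$. So the vertices of $h\cT'$ lying in $\PGL_2(A)o_\infty$ form finitely many orbits under the stabilizer of $h\cT'$ in $\PGL_2(A)$. Each is the origin of $O(q^{2N/p})$ segments of length $2N$ in $h\cT'$. Hence $\xi$ has $O(q^{2N/p})$ blocks of total degree $N$, while a normal series has $(q-1)q^{2N-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Write the series of Theorem \ref{thm1} as $\sum_{n\ge1}c_nt^{-n}$. By Christol's theorem \cite{Ch}, $(c_n)$ is $2$-automatic. It is classical that $H_n\ne0$ exactly when $n$ is the degree of the denominator of a convergent. There are $2^d$ polynomials of degree $d$. By Theorem \ref{thm1}, the word $10^{d_1-1}1\cdots0^{d_r-1}1$ therefore occurs in $(H_n)$ with frequency $2^{-1-d_1-\cdots-d_r}$. So every word of length $l$ which begins and ends with $1$ has frequency $2^{-l}$. Summing, the integers $n$ with $H_{n+i}=1$ for all $i$ in a finite set $I$ have density $2^{-|I|}$. Inclusion and exclusion give the frequency of every word.
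\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} B. Adamczewski and Y. Bugeaud, \emph{On the Maillet--Baker continued fractions}, J. Reine Angew. Math. 606 (2007), 105--121.

\bibitem{ADQZ} J.-P. Allouche, J. L. Davison, M. Queff\'elec and L. Q. Zamboni, \emph{Transcendence of Sturmian or morphic continued fractions}, J. Number Theory 91 (2001), 39--66.

\bibitem{BS} L. E. Baum and M. M. Sweet, \emph{Continued fractions of algebraic power series in characteristic $2$}, Ann. of Math. 103 (1976), 593--610.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Stationary measures and invariant subsets of homogeneous spaces (II)}, J. Amer. Math. Soc. 26 (2013), 659--734.

\bibitem{BQb} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{BN} V. Berth\'e and H. Nakada, \emph{On continued fraction expansions in positive characteristic: equivalence relations and some metric properties}, Expo. Math. 18 (2000), 257--284.

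\bibitem{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003), 153--171.

\bibitem{BR} M. W. Buck and D. P. Robbins, \emph{The continued fraction expansion of an algebraic power series satisfying a quartic equation}, J. Number Theory 50 (1995), 335--344.

\bibitem{BH} Y. Bugeaud and G.-N. Han, \emph{The Thue--Morse continued fractions in characteristic $2$ are algebraic}, Acta Arith. (2023).

\bibitem{BKL} Y. Bugeaud, D. H. Kim and S. B. Lee, \emph{On the L\'evy constants of Sturmian continued fractions}, arXiv:2004.09092.

\bibitem{Ch} G. Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. 9 (1979), 141--145.

\bibitem{DG} Y. Derriennic and Y. Guivarc'h, \emph{Th\'eor\`eme de renouvellement pour les groupes non moyennables}, C. R. Acad. Sci. Paris S\'er. A 277 (1973), 613--615.

\bibitem{ELM} M. Einsiedler, E. Lindenstrauss and A. Mohammadi, \emph{Diagonal actions in positive characteristic}, Duke Math. J. 169 (2020), 117--175.

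\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in: Random walks and geometry, de Gruyter, 2004, 431--444.

\bibitem{KS} A. Katok and R. J. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems 16 (1996), 751--778.

\bibitem{La} A. Lasjaunias, \emph{A survey of Diophantine approximation in fields of power series}, Monatsh. Math. 130 (2000), 211--229.

\bibitem{Ma} K. Mahler, \emph{On a theorem of Liouville in fields of positive characteristic}, Canad. J. Math. 1 (1949), 397--400.

\bibitem{MR} W. H. Mills and D. P. Robbins, \emph{Continued fractions for certain algebraic power series}, J. Number Theory 23 (1986), 388--404.

\bibitem{Pa} F. Paulin, \emph{Groupe modulaire, fractions continues et approximation diophantienne en caract\'eristique $p$}, Geom. Dedicata 95 (2002), 65--85.

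\bibitem{Pi} R. Pink, \emph{Compact subgroups of linear algebraic groups}, J. Algebra 206 (1998), 438--504.

\bibitem{PS} A. J. van der Poorten and J. Shallit, \emph{Folded continued fractions}, J. Number Theory 40 (1992), 237--250.

\bibitem{Ru} D. J. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems 10 (1990), 395--406.

\bibitem{Sc} W. M. Schmidt, \emph{On continued fractions and Diophantine approximation in power series fields}, Acta Arith. 95 (2000), 139--166.

\bibitem{Sh} J. Shallit, \emph{Simple continued fractions for some irrational numbers}, J. Number Theory 11 (1979), 209--217.

\bibitem{SW} D. Simmons and B. Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. 216 (2019), 337--394.

\end{thebibliography}

\end{document}
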